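\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\renewcommand{\Re}{\mathop{\rm Re}}
\renewcommand{\Im}{\mathop{\rm Im}}

\title{On the asymptotic stability of ground states in 3D Schr\"odinger equation down to the long range exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We treat the Schr\"odinger equation in three space dimensions with an attractive potential and the nonlinearity $\pm|u|^\alpha u$, $2/3\le\alpha\le1$. These are the powers between the long range exponent and the Strauss exponent, both included. We prove that a solution starting near a ground state splits into a ground state and radiation of size $t^{-3/2}$. The radiation scatters if $\alpha>2/3$ and acquires a logarithmic phase if $\alpha=2/3$. We verify the required spectral condition for all small ground states and, in the defocusing case, for ground states of any size outside a discrete set of frequencies. The main tool is a pseudoconformal estimate for the non-autonomous linearized dynamics.
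\end{abstract}

\section{Introduction}

We are concerned with solutions close to a solitary wave for the nonlinear Schr\"odinger equation (NLS) with a potential in three space dimensions (3-d):
\begin{align}
i\partial_tu&=[-\Delta+V(x)]u+g(u),\qquad g(u)=\kappa|u|^\alpha u,\qquad t>1,\ x\in\R^3,\label{eq:u}\\
u(1,x)&=u_0(x),\label{eq:ic}
\end{align}
where $\kappa=\pm1$ and $2/3\le\alpha\le1$. Starting at $t=1$ merely shortens the formulas. For $\kappa=-1$ and $\alpha=2/3$, the nonlinearity is the Dirac--Slater exchange term of density functional theory.

An attractive potential supports ground states $e^{i\omega t}Q_\omega(x)$, see \cite{RW}. One expects a nearby solution to shed radiation and settle on one of them. The exponent $\alpha=2/3$ is the natural limit for such a description. Already for $V=0$, linear scattering fails when $\alpha\le2/3$ \cite{Ba}, and at $\alpha=2/3$ small solutions obey a modified scattering law \cite{Oz,HN}.

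We show that the description is correct in the whole range $2/3\le\alpha\le1$. We obtain the free rate of decay for the radiation and its asymptotic profile, including the logarithmic correction at $\alpha=2/3$. The precise statement is in Section \ref{se:result}.

The asymptotic stability theory goes back to Soffer and Weinstein \cite{SW} and to Buslaev and Perelman \cite{BP}, see also \cite{PW,Cu} and the survey \cite{CM}. In 3-d, Gustafson, Nakanishi and Tsai \cite{GNT} treated small solutions in the energy space for $\alpha\ge4/3$. Kirr and Zarnescu \cite{KZ1,KZ2} introduced dispersive estimates for the time dependent linearization in 2-d. With this method Kirr and M{\i}zrak \cite{KM} reached $\alpha>1$ for small solutions in 3-d, and we know of no published result for a smaller power. An argument based on $L^{p'}\to L^p$ decay with $p=\alpha+2$ needs $3\alpha(\alpha+1)>2(\alpha+2)$, which is exactly $\alpha>1$. Cuccagna \cite{Cu2} suggested, for the translation invariant equation, that stability in weighted spaces should persist for all $\alpha>2/3$. Modified scattering around a solitary wave was proved for 1-d equations with a smooth nonlinearity by Chen \cite{Ch} and by Collot and Germain \cite{CG}. In higher dimensions the closest results with a potential concern solutions without a solitary wave: short range powers \cite{LZ}, the final state problem \cite{KaM}, and the Hartree equation \cite{Xi}.

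Two obstacles are present at $\alpha=2/3$. The free argument \cite{HN} needs more than $3/2$ powers of $J=x+2it\nabla$, while $g$ is only of class $C^{5/3}$. In addition, $J$ does not commute with the linearized equation, and $\|J^2r\|_2$ is expected to grow like $t^{1/2}$ for the radiation $r$, whereas that argument tolerates only a growth slower than $t^{1/4}$.

Our linear argument resembles that of \cite{KZ1}, where all terms linear in $r$ are kept in the propagator. One subtracts an explicit dispersive wave, estimates the difference in weighted spaces, and uses that decay to remove the weights. We carry out similar steps in a norm that contains $J^2$, and we find that the whole $t^{1/2}$ growth sits in a spatially localized term. The other ingredients have the following origins. The coefficients are frozen at the final time as in \cite{BP}. Correcting a power of $J$ by the potential is an idea of \cite{CGV}, and the oscillating linear term is integrated by parts in time as in \cite{Ch}. The equation for the profile is that of \cite{HN}. Two derivatives of $g(r)$ are controlled by an integration by parts of the type used in \cite{LV}, see also \cite{RS}.

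For large ground states the absence of internal modes and of embedded eigenvalues is usually assumed. Recent proofs of the latter property \cite{CGP,Ki} concern $V=0$. For $\kappa=1$ we exclude internal modes by a positivity argument, in the spirit of \cite{CGNT}. We then exclude embedded eigenvalues, outside a discrete set of frequencies, using Puiseux series as in \cite{Ho}.

Section \ref{se:prelim} describes the ground states and the hypotheses. Section \ref{se:result} contains the main theorem and the nonlinear part of its proof. The linear results on which it depends are proved in Section \ref{se:lin}. Section \ref{se:concl} lists what remains open.

\bigskip
\noindent{\bf Notations:} $H=-\Delta+V$; $\jx=(1+|x|^2)^{1/2}$; $\|\cdot\|_p$ is the norm of $L^p(\R^3)$; $\langle f,h\rangle=\int\bar fh$; $\hat f=\mathcal Ff$ is the unitary Fourier transform; $\sigma_3={\rm diag}(1,-1)$.

$\Sigma_2$ is the space with norm $\|f\|_{H^2}+\|\jx^2f\|_2$. For a small $\mu>0$ we set $w=e^{-\mu\jx}$, and $\cE^j$ is the space with norm $\|w^{-1}f\|_{H^j}$.

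Dots denote derivatives in $t$ and primes derivatives in $\omega$. $Dg$ is the real differential of $g$. Implicit constants may depend on $V$, $\alpha$ and the reference ground state, but never on time.

\section{Preliminaries. The branch of ground states.}\label{se:prelim}

A ground state is a positive solution $Q\in H^2$ of
\begin{equation}\label{eq:Q}
(H+\omega)Q+g(Q)=0,\qquad\omega>0.
\end{equation}
We use the following hypotheses on the potential.

\medskip\noindent{\bf (H1)}
\begin{itemize}
\item[(i)] $V\in C^2$ is real and decays exponentially, together with its derivatives of order at most two.
\item[(ii)] Zero is a regular point of $H$: the equation $f+(-\Delta)^{-1}Vf=0$ has no nonzero bounded solution.
\item[(iii)] $H$ has exactly one negative eigenvalue, $-\omega_0$.
\end{itemize}

Set $L_-=H+\omega+\kappa Q^\alpha$ and $L_+=L_-+\kappa\alpha Q^\alpha$. Since $L_-Q=0$ and $Q>0$, the operator $L_-$ is nonnegative and its kernel is spanned by $Q$.

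\begin{proposition}\label{pr:branch}
Assume (H1)(i). A ground state of frequency $\omega_*$ with $L_+$ invertible lies on a branch of ground states $Q=Q_\omega$, for $\omega$ near $\omega_*$. On this branch $Q$ is comparable to $\jx^{-1}e^{-\sqrt\omega|x|}$, $L_+Q'=-Q$, and
\begin{equation}\label{est:Q}
|\partial_x^\beta Q|\lesssim Q,\qquad|\partial_x^\beta Q'|\lesssim\jx Q\quad(|\beta|\le2),\qquad|Q''|\lesssim\jx^2Q.
\end{equation}
For small $\nu>0$, the map $\omega\mapsto e^{\nu\jx}Q_\omega^\alpha\in L^\infty$ is real analytic.
\end{proposition}

\noindent{\bf Proof.} Let $k=\sqrt{\omega_*}$ and $\Gamma_k=\jx^{-1}e^{-k\jx}$. As $V+\kappa Q^\alpha\to0$ at infinity, comparison with $e^{-k|x|/2}$ shows that $Q$ decays exponentially. Then, for large $|x|$, the function $|x|^{-1}e^{-k|x|}(1\pm|x|^{-1})$ is a subsolution ($+$) or a supersolution ($-$) for $L_-$. By the maximum principle, $f_*=Q/\Gamma_k$ lies between two positive constants.

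With $Q=\Gamma_kf$ and $\omega=k^2$, equation \eqref{eq:Q} reads
$$f+T_k\big[e^{\nu\jy}(V+\kappa\Gamma_k^\alpha f^\alpha)f\big]=0,\qquad
T_k(x,y)=\frac{\jx e^{-\nu\jy}}{4\pi\jy|x-y|}\,e^{-k(|x-y|+\jy-\jx)}.$$
Since $|x-y|+\jy-\jx\ge0$, the operator $T_k$ is bounded on the space $C_b$ of bounded continuous functions, and holomorphic for $\Re k>0$. Hence, for small $\nu$, the left side is holomorphic in $(k,f)$ near $(\sqrt{\omega_*},f_*)$.

Its differential in $f$ is $I+T_kM$, where $M$ is multiplication by a decaying function. By the Arzel\`a--Ascoli theorem $MT_k$ is compact, so $(T_kM)^2$ is compact and the Fredholm alternative applies. If $f+T_kMf=0$ then $L_+(\Gamma_kf)=0$, so $f=0$. The implicit function theorem gives a holomorphic family $f_k$, which is positive for real $k$. This proves the analyticity and the bounds without $x$ derivatives. The others follow from Schauder estimates on unit balls for \eqref{eq:Q} and for $L_+Q'=-Q$. $\Box$

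\medskip
We fix $\mu<\sqrt{\omega_*}/4$ so small that $V$, $Q^\alpha$, $\partial_\omega Q^\alpha$, $Q$, $Q'$ and their $x$ derivatives of order at most two are $O(w^4)$. Put $a=\kappa(1+\alpha/2)Q^\alpha$ and $b=\kappa(\alpha/2)Q^\alpha$. The linearized operator is
$$\cH=\cH_0+\cW,\qquad\cH_0=\sigma_3(-\Delta+\omega),\qquad\cW=\sigma_3\begin{pmatrix}V+a&b\\b&V+a\end{pmatrix}.$$
Let $G(k)$ be the operator with kernel $e^{ik|x-y|}/(4\pi|x-y|)$. For $\Im\lambda>0$,
$$R_0(\lambda)=(\cH_0-\lambda)^{-1}={\rm diag}\,(G(k_1),-G(k_2)),\qquad k_1^2=\lambda-\omega,\quad k_2^2=-\lambda-\omega,\quad\Im k_j>0.$$
For real $\lambda$ we define $R_0(\lambda)$ by the limit of the kernel. We call $\lambda$ {\it singular} if $\Im\lambda\ge0$ and $U=-R_0(\lambda)\cW U$ has a nonzero bounded solution. This covers eigenvalues and real resonances, including those at the thresholds $\pm\omega$.

\medskip\noindent{\bf (H2)} $L_+$ is invertible, $\langle Q,L_+^{-1}Q\rangle\ne0$, and no $\lambda\ne0$ is singular.

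\begin{proposition}\label{pr:spec}
Assume (H1).
\begin{itemize}
\item[(i)] For $\kappa=\pm1$, every ground state with $|\omega-\omega_0|+\|Q\|_\infty$ sufficiently small satisfies (H2).
\item[(ii)] For $\kappa=1$ there is exactly one ground state $Q_\omega$ for each $\omega\in(0,\omega_0)$. It satisfies (H2) unless $\omega$ belongs to a set $\mathcal N$ that has finitely many points in every interval $[\omega_1,\omega_0)$, $\omega_1>0$.
\end{itemize}
\end{proposition}

Part (i) covers the ground states that bifurcate from the eigenvalue $-\omega_0$, see \cite{RW}. The proof is given at the end of Section \ref{se:lin}.

\section{Main Result. Decay and asymptotics of the radiation.}\label{se:result}

Define
$$\Lambda(t)=\tfrac12\log t\quad{\rm if}\ \alpha=2/3,\qquad\qquad\Lambda(t)=-\int_t^\infty(2s)^{-3\alpha/2}ds\quad{\rm if}\ \alpha>2/3.$$

\begin{theorem}\label{th:main}
Let $2/3\le\alpha\le1$. Assume (H1)(i) and let $Q_{\omega_*}$ be a ground state satisfying (H2). There are $\varepsilon_0,C>0$ such that, whenever $\varepsilon=\|u_0-Q_{\omega_*}\|_{\Sigma_2}\le\varepsilon_0$, the solution of \eqref{eq:u}--\eqref{eq:ic} can be written for all $t\ge1$ as
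\begin{equation}\label{eq:dec}
u(t)=e^{i\theta(t)}Q_{\omega(t)}+r(t),\qquad\|r(t)\|_\infty\le C\varepsilon t^{-3/2}.
\end{equation}
There are real numbers $\omega_+,\theta_+$ with $|\omega_+-\omega_*|\le C\varepsilon$ and
\begin{equation}\label{est:par}
|\omega(t)-\omega_+|\le C\varepsilon^2t^{-2},\qquad|\theta(t)-\omega_+t-\theta_+|\le C\varepsilon^2t^{-1}.
\end{equation}
Moreover, there is $f_+\in L^2\cap L^\infty$ such that $f_{\rm as}(t)=f_+e^{-i\kappa|f_+|^\alpha\Lambda(t)}$ satisfies
\begin{gather}
\lim_{t\to\infty}\|r(t)-e^{it\Delta}\mathcal F^{-1}f_{\rm as}(t)\|_2=0,\label{est:L2}\\
\Big|r(t,x)-\frac{e^{i|x|^2/4t}}{(2it)^{3/2}}f_{\rm as}\Big(t,\frac x{2t}\Big)\Big|\le\frac{C\varepsilon}{t^{3/2}}\Big(\frac1{t^{1/10}}+\frac1{\jx}\Big).\label{est:point}
\end{gather}
\end{theorem}

For $\alpha>2/3$ we have $\Lambda(t)\to0$, so \eqref{est:L2} is ordinary scattering. The term $\jx^{-1}$ in \eqref{est:point} accounts for the distortion of the wave near the potential. Proposition \ref{pr:spec} gives:

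\begin{corollary}
Under (H1) alone, Theorem \ref{th:main} applies to all sufficiently small ground states bifurcating from $-\omega_0$, for either sign of $\kappa$. If $\kappa=1$, it applies to every $Q_{\omega_*}$ with $\omega_*\in(0,\omega_0)\setminus\mathcal N$.
\end{corollary}

\noindent{\bf Proof of Theorem \ref{th:main}.} Since $\alpha<4/3$, the solution is global and bounded in $H^1$, and it stays in $H^2$, see \cite[Chapters 4--6]{Caz}. The weight $\jx^2$ is propagated by the usual energy estimate with truncated weights, because $\|\jx\nabla u\|_2^2\lesssim\|\jx^2u\|_2\|u\|_{H^2}$. By Lemma \ref{le:comp} below, $g(u)$ is locally bounded in $\Sigma_2$. Duhamel's formula then gives $u\in C([1,\infty),\Sigma_2)\cap C^1([1,\infty),L^2)$.

Write $Q=Q_{\omega(t)}$ and $e^{-i\theta}r=\eta=\eta_1+i\eta_2$ with $\eta_1,\eta_2$ real. We determine $\theta,\omega$ in \eqref{eq:dec} by
\begin{equation}\label{eq:orth}
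\langle Q,\eta_1\rangle=\langle Q',\eta_2\rangle=0.
\end{equation}
At $r=0$ the Jacobian of these conditions in $(\omega,\theta)$ is $-\langle Q,Q'\rangle I$, which is invertible by (H2). So there are $C^1$ functions $\theta,\omega$ satisfying \eqref{eq:orth} as long as $\|r\|_\infty$ and $|\omega-\omega_*|$ stay small. Initially $|\omega(1)-\omega_*|+\|r(1)\|_{\Sigma_2}\lesssim\varepsilon$.

Let $\gamma=\dot\theta-\omega$ and $N(q,z)=g(q+z)-g(q)-Dg(q)z$. Then
\begin{gather}
i\partial_tr=-\Delta r+\cV(t)r+F,\qquad\cV(t)r=(V+a)r+e^{2i\theta}b\,\bar r,\label{eq:r}\\
F=N(e^{i\theta}Q,r)+e^{i\theta}(\gamma Q-i\dot\omega Q'),\label{eq:F}
\end{gather}
where $a,b$ are evaluated at $\omega(t)$. Since $Dg$ is H\"older continuous of order $\alpha$, and $|D^jg(q)|\lesssim|q|^{1+\alpha-j}$ for $q\neq0$,
\begin{equation}\label{est:N}
|N(q,z)|\lesssim\min\{|z|^{1+\alpha},|q|^{\alpha-1}|z|^2\},\qquad|N(q,z)-g(z)|\lesssim|q|^\alpha|z|.
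\end{equation}
Differentiating \eqref{eq:orth} and using $L_-Q=0$, $L_+Q'=-Q$ we find
\begin{align*}
\dot\omega\,(\langle Q,Q'\rangle-\langle Q',\eta_1\rangle)-\gamma\langle Q,\eta_2\rangle&=\langle Q,\Im N(Q,\eta)\rangle,\\
\gamma\,(\langle Q,Q'\rangle+\langle Q',\eta_1\rangle)-\dot\omega\langle Q'',\eta_2\rangle&=-\langle Q',\Re N(Q,\eta)\rangle.
\end{align*}
Therefore, by \eqref{est:Q} and \eqref{est:N},
\begin{equation}\label{est:mod}
|\gamma|+|\dot\omega|\lesssim\int\jx Q^\alpha|r|^2dx\lesssim\|r\|_\infty^2.
\end{equation}

We now introduce the norms. For a function $h$ considered at time $t$, set
$$\tilde h=e^{-i|x|^2/4t}h,\qquad\cP h(\xi)=e^{it|\xi|^2}\hat h(\xi),\qquad K=J\cdot J=|x|^2+4it\,x\cdot\nabla+6it-4t^2\Delta.$$
We have $\widetilde{Kh}=-4t^2\Delta\tilde h$. The operator $K$ commutes with $i\partial_t+\Delta$, and $i\partial_t\cP h=\cP(i\partial_t+\Delta)h$. The formula for the free kernel and the Cauchy--Schwarz inequality in $\xi$ give, respectively,
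\begin{equation}\label{est:lens}
(e^{it\Delta}\tilde h)(2t\xi)=(2it)^{-3/2}\cP h(\xi),\qquad\|e^{it\Delta}f-f\|_\infty\lesssim t^{1/4}\|\Delta f\|_2.
\end{equation}
It follows that
\begin{equation}\label{est:sup}
\|h\|_\infty\lesssim t^{-3/2}\|\cP h\|_\infty+t^{-7/4}\|Kh\|_2.
\end{equation}
Elliptic regularity for $\tilde h$, and direct inspection of $K$, give for each $\nu>0$
\begin{equation}\label{est:loc}
\|e^{-\nu\jx}h\|_{H^2}\lesssim\|h\|_\infty+t^{-2}\|Kh\|_2,\qquad\|\jx^2Kh\|_2\lesssim t^2\|h\|_{\cE^2}.
\end{equation}
Fix $\delta=1/10$ and let $m=\min\{1,t^{-1/2}\jx\}$. Define
\begin{gather*}
\|h\|_{(t)}=t^{3/2}\|h\|_\infty+\inf_{Kh=h_1+h_2}\big(t^{-\delta}\|h_1\|_2+t^{-1/2}\|\jx^2h_2\|_2\big),\qquad\|r\|_{Y_T}=\sup_{1\le t\le T}\|r(t)\|_{(t)},\\
\|F\|_{Z_T}=\sup_{1\le t\le T}\big(t^{5/2}\|F\|_\infty+t^{1-\delta}\|mKF\|_2+t\|\cP F\|_\infty\big).
\end{gather*}
By \eqref{est:loc},
\begin{equation}\label{est:Zloc}
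\|F\|_{Z_T}\lesssim\sup_{1\le t\le T}t^{5/2}\|F\|_{\cE^2}.
\end{equation}

The norm $Y_T$ lets $Kr$ grow like $t^{1/2}$, but only in a localized part. The weight $m$ hides that part from the nonlinear estimate, and the smoothing effect compensates for the weight. A localized forcing of size $t^{-5/2}$ is admissible, and this is precisely the size of $g(r)$ when $\alpha=2/3$. The next lemma turns this count into estimates.

\begin{lemma}\label{le:N}
Let $t\ge1$, $r\in\Sigma_2$, $\|r\|_{(t)}\le M\le1$ and $n=N(e^{i\theta}Q,r)$. Then
\begin{itemize}
\item[(i)] $\|n\|_\infty\lesssim M^{4/3}t^{-5/2}$ and $\|mKn\|_2\lesssim M^{4/3}t^{-1+\delta}$;
\item[(ii)] $\|\cP r\|_\infty\lesssim M$ and $\|\cP n-(2t)^{-3\alpha/2}g(\cP r)\|_\infty\lesssim M^{4/3}t^{-5/4+\delta}$;
\item[(iii)] $|\tilde r(x)-(2it)^{-3/2}\cP r(x/2t)|\lesssim Mt^{-3/2}(t^{-1/4+\delta}+\jx^{-1})$.
\end{itemize}
\end{lemma}

Let us first finish the proof of the theorem. Take $M=C_0\varepsilon$ with $C_0$ large. Suppose that on $[1,T]$ the decomposition exists, $|\omega-\omega_*|\le M$ and $\|r\|_{Y_T}\le M$. By \eqref{est:mod}, $|\gamma|+|\dot\omega|\lesssim M^2t^{-3}$. Lemma \ref{le:N} and \eqref{est:Zloc} give $\|F\|_{Z_T}\lesssim M^{4/3}$. Theorem \ref{th:lin} of the next section then yields
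\begin{equation}\label{est:use}
\|\cV(t)r\|_1\lesssim(\varepsilon+M^{4/3})t^{-5/4},\qquad\|r\|_{Y_T}\lesssim\varepsilon+M^{4/3}+\sup_{1\le t\le T}\|\cP r\|_\infty.
\end{equation}
Let $f=\cP r$. By \eqref{eq:r}, \eqref{eq:F}, the first bound in \eqref{est:use} and Lemma \ref{le:N}(ii),
\begin{equation}\label{eq:f}
i\partial_tf=\kappa(2t)^{-3\alpha/2}|f|^\alpha f+e,\qquad\|e(t)\|_\infty\lesssim(\varepsilon+M^{4/3})t^{-1-3/20}.
\end{equation}
The first term on the right does not change $|f|$, so $\|f(t)\|_\infty\lesssim\varepsilon+M^{4/3}$. Consequently
$$\|r\|_{Y_T}+\sup_{1\le t\le T}|\omega-\omega_*|\le C_1(\varepsilon+M^{4/3}),$$
with $C_1$ independent of $T$ and $C_0$. Choose $C_0\ge4C_1$ and then $\varepsilon_0$ small, so that the right side is at most $M/2$. All quantities are continuous in $T$, hence the bounds hold for every $T$. This proves \eqref{eq:dec}. Integrating \eqref{est:mod} gives \eqref{est:par}.

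Next let $B(t)=\kappa\int_1^t(2s)^{-3\alpha/2}|f|^\alpha ds$. By \eqref{eq:f}, $e^{iB}f=f_0+O(\varepsilon t^{-3/20})$ uniformly in $\xi$, for some bounded $f_0$. Since $\alpha\ge2/3$, we get $|f|^\alpha=|f_0|^\alpha+O(t^{-1/10})$. Hence $B=\kappa|f_0|^\alpha\Lambda(t)+B_0+O(t^{-1/10})$ with $B_0$ real and independent of $t$. For $f_+=e^{-iB_0}f_0$ we conclude that
$$\|f(t)-f_{\rm as}(t)\|_\infty\lesssim\varepsilon t^{-1/10}.$$
Together with Lemma \ref{le:N}(iii) this gives \eqref{est:point}. Finally, $\langle\xi\rangle f(t)$ is bounded in $L^2$, and so $\langle\xi\rangle f_+\in L^2$ by Fatou's lemma. Uniform convergence therefore implies \eqref{est:L2}.

The proof of Lemma \ref{le:N} uses the following inequality, which depends on $\alpha>1/2$.

\begin{lemma}\label{le:comp}
Let $\rho=1$ or $\rho=m$. For complex valued $f\in H^2$ we have $g(f)\in H^2$ and
$$\|\rho\nabla^2g(f)\|_2\lesssim\|f\|_\infty^\alpha\|\rho\nabla^2f\|_2,\qquad\|\rho|\nabla f|^2\|_2\lesssim\|f\|_\infty\|\rho\nabla^2f\|_2.$$
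\end{lemma}

\noindent{\bf Proof of Lemma \ref{le:comp}.} The weight is radial and nondecreasing, so ${\rm div}(\rho^2x/|x|^2)\ge\rho^2/|x|^2$. This gives the Hardy inequality $\|\rho\varphi/|x|\|_2\le2\|\rho\nabla\varphi\|_2$. Note also that $|\nabla\rho|\le\rho/|x|$.

Let $h$ be $\Re f$ or $\Im f$, let $\tau>0$, and put $\Phi(s)=\int_0^s(\tau^2+\sigma^2)^{\alpha-1}d\sigma$. Because $2\alpha-2>-1$, we have $|\Phi(s)|\lesssim(\tau^2+s^2)^{\alpha-1/2}$ uniformly in $\tau$. Integration by parts gives
\begin{align*}
I:=\int\rho^2(\tau^2+h^2)^{\alpha-1}(\partial_jh)^4&=-\int\Phi(h)(\partial_jh)^2\big(3\rho^2\partial_j^2h+2\rho\,\partial_j\rho\,\partial_jh\big)\\
&\lesssim I^{1/2}(\tau+\|f\|_\infty)^\alpha\|\rho\nabla^2f\|_2.
\end{align*}
The integral $I$ is finite since $H^2\subset W^{1,4}$, so we may divide by $I^{1/2}$. Taking $\alpha=1$ gives the second inequality. For the first, let $g_\tau(z)=\kappa(\tau^2+|z|^2)^{\alpha/2}z$. As $\alpha\le1$,
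$$|\nabla^2g_\tau(f)|\lesssim(\tau+\|f\|_\infty)^\alpha|\nabla^2f|+\sum_{h,j}(\tau^2+h^2)^{(\alpha-1)/2}(\partial_jh)^2.$$
We use the bound for $I$ and let $\tau\to0$, noting that $g_\tau(f)\to g(f)$ in $L^2$. $\Box$

\medskip\noindent{\bf Proof of Lemma \ref{le:N}.} Put $z=\tilde r$ and $L=Mt^{-3/2}$, so that $|z|\le L$ and $L^\alpha\le M^{2/3}t^{-1}$. By the definition of the norm,
\begin{equation}\label{eq:z}
-\Delta z=f_1+f_2,\qquad\|f_1\|_2\lesssim Mt^{-2+\delta},\qquad\|\jx^2f_2\|_2\lesssim L.
\end{equation}

{\it (i)} The first bound is contained in \eqref{est:N}. The operators $\partial_j\partial_k\Delta^{-1}$ are bounded on $L^2$. They are also bounded for the norm $\|\jx\,\cdot\,\|_2$, by Hardy's inequality in the variable $\xi$. So \eqref{eq:z} implies
\begin{equation}\label{est:mz}
\|m\nabla^2z\|_2\lesssim Mt^{-2+\delta}+t^{-1/2}L\lesssim Mt^{-2+\delta}.
\end{equation}
By gauge invariance $\tilde n=N(q,z)$, where $q=e^{i\theta-i|x|^2/4t}Q$. By \eqref{est:Q}, $|\nabla^jq|\lesssim\jx^jQ$ for $j\le2$. We distinguish two regions.

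Where $Q>2L$, we differentiate $N(q,z)=\int_0^1(1-s)D^2g(q+sz)[z,z]\,ds$. Here $|q+sz|$ is comparable to $Q$, and we obtain
$$|\nabla^2\tilde n|\lesssim Q^{\alpha-1}\big(\jx^2L^2+|\nabla z|^2+L|\nabla^2z|\big).$$

Where $Q<3L$, we have $\tilde n=g(\zeta)-g(q)-Dg(q)z$ with $\zeta=z+\chi(Q/L)q$. Here $\chi$ is smooth, $\chi=1$ on $[0,3]$ and $\chi=0$ on $[4,\infty)$. On all of $\R^3$, $|\zeta|\lesssim L$ and $|\nabla^2(\zeta-z)|\lesssim\jx^2\min\{Q,L\}$. In this region we also have
$$|\nabla^2g(q)|+|\nabla^2(Dg(q)z)|\lesssim Q^\alpha\big(\jx^2L+L^{-1}|\nabla z|^2+|\nabla^2z|\big).$$

Thus, almost everywhere,
$$|\nabla^2\tilde n|\lesssim|\nabla^2g(\zeta)|+L^\alpha|\nabla^2z|+L^{\alpha-1}|\nabla z|^2+\jx^2L\min\{Q,L\}^\alpha.$$
Let $s=1/30$. Then $\min\{Q,L\}^c\le Q^sL^{c-s}$ for $c=\alpha$ and $c=1$, and $\|m\jx^2Q^s\|_2\lesssim t^{-1/2}$. Lemma \ref{le:comp} and \eqref{est:mz} give
$$\|m\nabla^2\tilde n\|_2\lesssim L^\alpha\big(Mt^{-2+\delta}+t^{-1/2}L^{1-s}\big)\lesssim M^{4/3}t^{-3+\delta}.$$
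Multiplying by $4t^2$ proves (i).

{\it (ii), (iii)} Let $z_2=(-\Delta+t^{-1})^{-1}f_2$ and $z_1=z-z_2$. The kernel $e^{-|x|/\sqrt t}/(4\pi|x|)$ has $L^1$ norm $t$ and $L^2$ norm $O(t^{1/4})$. So \eqref{eq:z} gives
$$|z_2|\lesssim L\jx^{-1},\qquad\|z_2\|_1\lesssim tL,\qquad\|z_2\|_2\lesssim t^{1/4}L.$$
Since $-\Delta z_1=f_1+z_2/t$, it follows that $\|z_1\|_\infty\lesssim L$ and $\|\Delta z_1\|_2\lesssim Mt^{-2+\delta}$. We apply \eqref{est:lens} to $z_1$ and the $L^1\to L^\infty$ estimate to $z_2$:
\begin{equation}\label{est:z1}
\|e^{it\Delta}z-z_1\|_\infty\lesssim Mt^{-7/4+\delta}.
\end{equation}
By \eqref{est:lens}, this proves (iii) and $\|\cP r\|_\infty\lesssim M$.

In the same way, $\|\Delta g(z_1)\|_2\lesssim L^\alpha Mt^{-2+\delta}$ by Lemma \ref{le:comp}, and $\|g(z)-g(z_1)\|_1\lesssim L^\alpha tL$. Therefore $e^{it\Delta}g(z)$ differs from $g(z_1)$ by $O(L^\alpha Mt^{-7/4+\delta})$. By \eqref{est:z1}, so does $g(e^{it\Delta}z)$. In view of \eqref{est:lens},
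$$\|\cP g(r)-(2t)^{-3\alpha/2}g(\cP r)\|_\infty\lesssim M^{4/3}t^{-5/4+\delta}.$$
Finally, the geometric mean of the bounds in \eqref{est:N} gives $|n-g(r)|\lesssim Q^{\alpha/2}L^{1+\alpha/2}$. Hence $\|\cP(n-g(r))\|_\infty\lesssim M^{4/3}t^{-2}$. This completes the proof of Lemma \ref{le:N} and of Theorem \ref{th:main}. $\Box$

\section{Linear Estimates}\label{se:lin}

We recall two facts about the free equation. First, if $(i\partial_t+\Delta)h=G_1+G_2$ on $[1,t]$, then
\begin{equation}\label{est:KY}
\|h\|_{L^\infty L^2}+\|\jx^{-1}h\|_{L^2L^2}\lesssim\|h(1)\|_2+\|G_1\|_{L^1L^2}+\|\jx G_2\|_{L^2L^2},
\end{equation}
with a constant independent of $t$, see \cite{KY}. Second, $wG(k)w$ is holomorphic for $\Im k>-\mu$, and
\begin{equation}\label{est:G}
\|wG(k)w\|_{L^2\to H^j}\lesssim(1+|k|)^{j-1},\qquad j=0,2,\quad\Im k\ge-\mu/2.
\end{equation}
This classical bound, see \cite{Ra}, follows from Huygens' principle and the formula $G(k)=\int_0^\infty e^{iks}|\nabla|^{-1}\sin(s|\nabla|)\,ds$.

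Our aim is the following estimate for the non-autonomous linearized equation. The forcing $F$ is now arbitrary.

\begin{theorem}\label{th:lin}
Assume (H1)(i), and (H2) at $\omega_*$. Let $\theta,\omega\in C^1[1,T]$, with $\sup|\omega-\omega_*|$ sufficiently small and
$$|\dot\theta-\omega|+|\dot\omega|\le\sigma t^{-3},\qquad\sigma\le1.$$
Let $F$ be bounded in $\Sigma_2$, with $\jx^2F$ continuous in $L^2$. Let $r\in C([1,T],\Sigma_2)$ satisfy \eqref{eq:r} and \eqref{eq:orth}. Put
$$E=\|r(1)\|_{\Sigma_2}+\|F\|_{Z_T}+\sigma\|r\|_{Y_T}.$$
Then, with constants independent of $T$,
$${\rm(i)}\ \ \|\cV(t)r(t)\|_1\lesssim Et^{-5/4},\qquad\qquad{\rm(ii)}\ \ \|r\|_{Y_T}\lesssim E+\sup_{1\le t\le T}\|\cP r(t)\|_\infty.$$
\end{theorem}

We begin with a fixed $\omega$. The vectors $\Phi_0=(Q,-Q)$ and $\Phi_1=(Q',Q')$ satisfy $\cH\Phi_0=0$ and $\cH\Phi_1=-\Phi_0$. The projection
$$PU=\frac{\langle Q',U_1-U_2\rangle\Phi_0+\langle Q,U_1+U_2\rangle\Phi_1}{2\langle Q,Q'\rangle}$$
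onto their span commutes with $\cH$. We damp these two modes by setting
$$\cW_1=\cW-iP,\qquad\cH_1=\cH_0+\cW_1,\qquad\Omega(t)=-i\cW_1e^{-it\cH_1}.$$
Note that $\|\cW_1U\|_{\cE^j}\lesssim\|wU\|_{H^j}$ for $j=0,2$.

\begin{lemma}\label{le:ker}
Uniformly for $\omega$ near $\omega_*$, we have $\|\Omega(t)\|_{\cE^j\to\cE^j}\lesssim(1+t)^{-3/2}$ for $t\ge0$ and $j=0,2$. For $t\ge1/2$,
$$\Omega(t)=\sum_\pm e^{\mp i\omega t}\Omega_\pm(t),\qquad\|\Omega_\pm(t)\|_{\cE^0\to\cE^2}+t\|\dot\Omega_\pm(t)\|_{\cE^0\to\cE^2}\lesssim t^{-3/2}.$$
\end{lemma}

\noindent{\bf Proof.} For $t\le1/2$ it suffices to note that $e^{-it\cH_1}$ is a group on $L^2$ and on $H^2$. For larger $t$ we deform a contour, as in \cite{Ra}. The operator $A(\lambda)=\cW_1R_0(\lambda)$ is compact on $\cE^0$.

We claim that $I+A(\lambda)$ is invertible when $\omega=\omega_*$ and $\Im\lambda\ge0$. If $f+A(\lambda)f=0$, then $U=R_0(\lambda)f$ is bounded and $(\cH-iP-\lambda)U=0$. Apply $P$. Since $\cH$ is nilpotent on the range of $P$ and $\lambda\ne-i$, we get $PU=0$. Hence $U=-R_0(\lambda)\cW U$, and (H2) gives $U=0$ if $\lambda\ne0$. If $\lambda=0$, then $U\in H^2$, $L_+(U_1+U_2)=0$ and $L_-(U_1-U_2)=0$. So $U$ is a multiple of $\Phi_0$, and $U=PU=0$. The claim follows.

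Let $\mathcal D$ be the region $\Im\lambda\ge-c(1+|\Re\lambda|)^{1/2}$, cut along the two vertical segments below $\pm\omega$. For small $c$, the continuations of $k_1,k_2$ to $\mathcal D$ satisfy $\Im k_j\ge-\mu/2$. By \eqref{est:G}, $A$ is holomorphic in $\mathcal D$ and $\|A(\lambda)\|_{\cE^0\to\cE^j}\lesssim(1+|\lambda|)^{(j-1)/2}$. In particular $A$ is small on $\cE^0$ for large $|\lambda|$. By the claim and compactness, $(I+A)^{-1}$ is uniformly bounded in $\mathcal D$ if $c$ is small and $\omega$ is near $\omega_*$. Near $\lambda=\omega$ it is holomorphic in $k_1$, and near $\lambda=-\omega$ in $k_2$.

For large $\Im\lambda$, the Laplace transform of $\Omega$ is
$$\int_0^\infty e^{i\lambda t}\Omega(t)\,dt=-\cW_1(\cH_1-\lambda)^{-1}=-A(\lambda)(I+A(\lambda))^{-1}.$$
Apply the inversion formula to an element of $\cE^2$ and move the contour to $\partial\mathcal D$. This is allowed because $\|A\|_{\cE^0\to\cE^0}\to0$ at infinity. The resulting formula extends to $\cE^0$ by density.

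The lower boundary contributes an operator from $\cE^0$ to $\cE^2$ that decays exponentially for $t\ge1/2$, together with its time derivative. We include it in the $+$ term. On the two sides of a cut, at $\lambda=\pm\omega-is$, the relevant $k_j$ takes opposite values of modulus $s^{1/2}$. So the cuts contribute
$$e^{\mp i\omega t}\int_0^{c'}e^{-st}B_\pm(s)\,ds,\qquad\|B_\pm(s)\|_{\cE^0\to\cE^2}\lesssim s^{1/2}.$$
The stated bounds follow. $\Box$

\medskip\noindent{\bf Proof of Theorem \ref{th:lin}.}

{\it Freezing the coefficients.} Let $\bar\omega=\omega(T)$ and $\Theta(t)=\theta(T)+\bar\omega(t-T)$. Integrating backward from $T$,
\begin{equation}\label{est:freeze}
|\omega(t)-\bar\omega|\lesssim\sigma t^{-2},\qquad|\theta(t)-\Theta(t)|\lesssim\sigma t^{-1}.
\end{equation}
From now on $\cH_0,\cW_1,P,\Omega$ are taken at $\bar\omega$. Set
$$U=(e^{-i\Theta}r,\ e^{i\Theta}\bar r),\qquad\cS=\cW_1U,\qquad S=e^{i\Theta}\cS_1,$$
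where $\cS_1$ is the first component of $\cS$. By \eqref{eq:orth} and \eqref{est:freeze}, $\|PU\|_{\cE^2}\lesssim\sigma t^{-1}\|r\|_\infty$. By \eqref{est:loc}, $\|wr\|_{H^2}\lesssim t^{-3/2}\|r\|_{Y_T}$. Using \eqref{est:freeze} also for the coefficients of $\cV(t)$, we find
\begin{equation}\label{est:mis}
\|\cV(t)r-S\|_{\cE^2}\lesssim\sigma t^{-5/2}\|r\|_{Y_T}.
\end{equation}
By \eqref{est:Zloc}, therefore,
$$i\partial_tr=-\Delta r+S+F_1,\qquad\|F_1\|_{Z_T}\lesssim E.$$

{\it The free part.} Let $v$ solve $i\partial_tv=-\Delta v+F_1$ with $v(1)=r(1)$. Split $KF_1=G_1+G_2$, where $G_1$ is the restriction to $\jx>t^{1/2}$. Then $\|G_1\|_2\lesssim Et^{-1+\delta}$ and $\|\jx G_2\|_2\lesssim Et^{-1/2+\delta}$. By \eqref{est:KY},
\begin{equation}\label{est:Kv}
\|Kv(t)\|_2+\|\jx^{-1}Kv\|_{L^2([1,t],L^2)}\lesssim Et^\delta.
\end{equation}
Also $\|\partial_t\cP v\|_\infty\lesssim E/t$. Hence \eqref{est:sup} gives $\|v\|_\infty\lesssim Et^{-3/2}(1+\log t)\lesssim Et^{-5/4}$.

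Let $U^0=(e^{-i\Theta}v,e^{i\Theta}\bar v)$ and $\cS^0=\cW_1U^0$. The forcing cancels in the difference $U-U^0$, which vanishes at $t=1$ and solves $i\partial_t(U-U^0)=\cH_1(U-U^0)+\cS^0$. Thus
\begin{equation}\label{eq:S}
\cS(t)=\cS^0(t)+\int_1^t\Omega(t-s)\cS^0(s)\,ds.
\end{equation}
Lemma \ref{le:ker} gives $\|\cS(t)\|_{\cE^0}\lesssim Et^{-5/4}$. With \eqref{est:mis}, this proves (i).

Put $E_1=E+\sup_t\|\cP r\|_\infty$. Since $\cP v=\cP r+i\int_1^t\cP S\,ds$, we now have $\|\cP v\|_\infty\lesssim E_1$. So the logarithm disappears: by \eqref{est:sup}, \eqref{est:loc} and \eqref{est:Kv},
\begin{equation}\label{est:v}
\|v\|_\infty+\|w^{1/2}v\|_{H^2}\lesssim E_1t^{-3/2}.
\end{equation}
The equation for $v$ can be written as
$$4it^2\partial_tv=Kv-(|x|^2+4it\,x\cdot\nabla+6it)v+4t^2F_1.$$
After multiplication by $w$, the last two terms are $O(E_1t^{-1/2})$ in $L^2$. With \eqref{est:Kv} we obtain
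\begin{equation}\label{est:vt}
\|s^2w\,\partial_sv\|_{L^2([1,t],L^2)}\lesssim E_1t^\delta.
\end{equation}

{\it The localized source.} Call a function $h$ {\it slow} if, for $1\le t\le T$,
$$\|h(t)\|_{\cE^2}\lesssim E_1t^{-3/2},\qquad\|s^2\partial_sh\|_{L^2([1,t],\cE^0)}\lesssim E_1t^\delta.$$
By \eqref{est:v} and \eqref{est:vt}, $\cS^0=\sum_\pm e^{\mp i\bar\omega t}\cS^0_\pm$ with $\cS^0_\pm$ slow. We claim that $\cS$ has the same form.

Let $\chi$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[2/3,\infty)$. The integral in \eqref{eq:S} equals $\sum_\pm e^{\mp i\bar\omega t}(I_\pm+I\!I_\pm)$, where
\begin{align*}
I_\pm&=\int_1^t\chi(s/t)\,\Omega_\pm(t-s)\,e^{\pm i\bar\omega s}\cS^0(s)\,ds,\\
I\!I_\pm&=\int_0^{t-1}\big(1-\chi(1-\tau/t)\big)\,e^{\pm i\bar\omega\tau}\,\Omega(\tau)\,\cS^0_\pm(t-\tau)\,d\tau.
\end{align*}
In $I_\pm$ we have $t-s\ge t/3\ge1/2$, and $\int\|\cS^0\|_{\cE^0}ds\lesssim E_1$. Lemma \ref{le:ker} gives $\|I_\pm\|_{\cE^2}\lesssim E_1t^{-3/2}$ and $\|\partial_tI_\pm\|_{\cE^0}\lesssim E_1t^{-5/2}$. So $I_\pm$ is slow.

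In $I\!I_\pm$ we have $t-\tau\ge t/2$, and the norm of $\Omega$ is integrable. Hence $\|I\!I_\pm\|_{\cE^2}\lesssim E_1t^{-3/2}$. Its time derivative has three parts. The part containing $\partial_t\cS^0_\pm$ has the required bound by Young's inequality. The part containing $\chi'$ is $O(E_1t^{-3})$. The boundary term is $O(E_1)$ and vanishes for $t\ge2$. This proves the claim. Consequently
\begin{equation}\label{eq:S02}
S=S_0+e^{2i\bar\omega t}S_2,\qquad S_0,\ S_2\ {\rm slow}.
\end{equation}

{\it Removing the weights.} The function $y=r-v$ solves $(i\partial_t+\Delta)y=S$ with $y(1)=0$. Since $\|e^{i\tau\Delta}\|_{L^1\cap H^2\to L^\infty}\lesssim(1+\tau)^{-3/2}$, we have
\begin{equation}\label{est:y}
\|y(t)\|_\infty\lesssim E_1\int_1^t(1+t-s)^{-3/2}s^{-3/2}ds\lesssim E_1t^{-3/2}.
\end{equation}
It remains to decompose $Ky$. The operator $\mathcal R=(-\Delta+2\bar\omega)^{-1}$ maps $\cE^0$ to $\cE^2$. Put
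$$y_2=-e^{2i\bar\omega t}\mathcal RS_2,\qquad S_3=ie^{2i\bar\omega t}\mathcal R\,\partial_tS_2,\qquad X=K(y-y_2)+4t^2S_0.$$
Then $(i\partial_t+\Delta)(y-y_2)=S_0+S_3$. In the equation for $X$ the terms $4t^2\Delta S_0$ cancel:
$$(i\partial_t+\Delta)X=(|x|^2+4it\,x\cdot\nabla+14it)S_0+4it^2\partial_tS_0+KS_3.$$
Multiply the right side by $\jx$ and take the $L^2$ norm. The first term gives $O(E_1t^{-1/2})$. By \eqref{est:loc}, the other two give $O(t^2\|\partial_tS_0\|_{\cE^0}+t^2\|\partial_tS_2\|_{\cE^0})$. As $\|X(1)\|_2\lesssim E_1$, estimates \eqref{est:KY} and \eqref{eq:S02} yield $\|X(t)\|_2\lesssim E_1t^\delta$.

We have thus obtained
$$Kr=\underbrace{Kv+X}_{h_1}+\underbrace{Ky_2-4t^2S_0}_{h_2},\qquad\|h_1\|_2\lesssim E_1t^\delta,\qquad\|\jx^2h_2\|_2\lesssim E_1t^{1/2}.$$
Together with \eqref{est:v} and \eqref{est:y}, this proves (ii). $\Box$

\medskip
Our last task is to verify the spectral hypothesis. By the Fredholm alternative, $\lambda$ is singular exactly when $I+\cW R_0(\lambda)$ is not invertible on $\cE^0$. The map $(U_1,U_2)\mapsto(\bar U_2,\bar U_1)$ shows that the singular set is symmetric under $\lambda\mapsto-\bar\lambda$.

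\medskip\noindent{\bf Proof of Proposition \ref{pr:spec}.}

{\it (i)} By the maximum principle outside a fixed ball, $Q\lesssim\|Q\|_\infty e^{-\sqrt{\omega_0}|x|/2}$. So $w^{-4}Q^\alpha$ is uniformly small. For $\Im k\ge0$, the operator $I+VG(k)$ is invertible unless $k^2=-\omega_0$. This follows from (H1) and from the absence of positive eigenvalues and positive resonances for $H$, see \cite{Ag}. By \eqref{est:G}, the inverse is uniformly bounded away from that point. By perturbation, no $\lambda$ with $|\lambda|\ge\omega_0/2$ is singular.

The singular points in $|\lambda|<\omega_0/2$ are eigenvalues of $\cH$. The Riesz projection of $\cH$ for this disc has rank two, like that of $\sigma_3(H+\omega_0)$.

If $\kappa=1$, then $L_+>0$. If $\kappa=-1$, then $\langle Q,L_+Q\rangle<0$, while the second min-max value of $L_+$ is at least $\omega-2\|Q\|_\infty^\alpha>0$. In both cases $L_+$ is invertible. Hence $\Phi_0$ and $\Phi_1$ span the range of the Riesz projection, and $0$ is the only eigenvalue in the disc. If $\langle Q,Q'\rangle$ were zero, we could solve $L_-\varphi=Q'$. Then $\cH(\varphi,-\varphi)=\Phi_1$ would give a third generalized eigenvector, which is impossible.

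{\it (ii) The branch.} For $0<\omega<\omega_0$, the functional $\frac12\langle f,(H+\omega)f\rangle+\frac1{\alpha+2}\|f\|_{\alpha+2}^{\alpha+2}$ is coercive on $H^1$, because $V+\omega/2\ge0$ outside a ball. It is weakly lower semicontinuous and takes negative values. A nonnegative minimizer is a ground state. If $Q_1,Q_2$ are two ground states of frequency $\omega$, we test $L_-\ge0$ for each of them on the other and add. This gives $\int(Q_1^\alpha-Q_2^\alpha)(Q_1^2-Q_2^2)\le0$, so $Q_1=Q_2$.

Since $L_+>0$, the first two conditions in (H2) hold and Proposition \ref{pr:branch} applies at every $\omega$. Pairing \eqref{eq:Q} with $Q$ gives, for $\omega\ge\omega_0/2$,
$$\|Q\|_{H^1}\lesssim\|Q\|_{\alpha+2},\qquad\|Q\|_{\alpha+2}^{\alpha+2}\le(\omega_0-\omega)\|Q\|_2^2.$$
So $Q_\omega\to0$ in $H^1$ as $\omega\to\omega_0$, and then in $H^2$ by \eqref{eq:Q}. Part (i) therefore applies near $\omega_0$.

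{\it Nonreal points, the gap and the threshold.} A solution of $U=-R_0(\lambda)\cW U$ satisfies
\begin{equation}\label{eq:BdG}
(L_--\lambda)U_1+b(U_1+U_2)=0,\qquad(L_-+\lambda)U_2+b(U_1+U_2)=0,
\end{equation}
with $b>0$. If $\Im\lambda>0$, then $U\in H^2$ and $\langle U,\sigma_3\cH U\rangle=\lambda\langle U,\sigma_3U\rangle$. Both brackets are real, so both vanish. Since $\sigma_3\cH\ge0$, we get $\cH U=0$ and hence $U=0$.

Now let $0<\lambda\le\omega$. Then $U_2\in H^1$ and $U_1\in\dot H^1$, with $U_1\in H^1$ if $\lambda<\omega$. Pairing both equations with $Q$ and subtracting gives $\langle Q,U_1+U_2\rangle=0$. So $U_1=cQ+U_1^\perp$ and $U_2=-cQ+U_2^\perp$, with $U_j^\perp\perp Q$. Pair the equations with $U_1$ and $U_2$ and add. The terms $\mp\lambda|c|^2\|Q\|_2^2$ cancel, and in the sense of quadratic forms
$$\langle U_1^\perp,(L_--\lambda)U_1^\perp\rangle+\langle U_2^\perp,(L_-+\lambda)U_2^\perp\rangle+\int b\,|U_1+U_2|^2=0.$$
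By (H1)(iii) and the min-max principle, $-\omega$ is the only negative eigenvalue of $H+Q^\alpha$. Thus $L_-\ge\omega$ on $Q^\perp$, and by density the form $L_--\omega$ is nonnegative on $Q^\perp\cap\dot H^1$. All three terms are therefore nonnegative, and must vanish. We get $U_2^\perp=0$ and $U_1=-U_2=cQ$. Then \eqref{eq:BdG} forces $c=0$.

{\it Embedded points.} Let $\mathcal Z$ be the set of real pairs $(\omega,\lambda)$, with $\lambda>\omega$, for which $\lambda$ is singular at $Q_\omega$. Fix $\omega_1>0$ and choose $\mu$ suitable for all $\omega\ge\omega_1/2$. The set $\mathcal Z\cap\{\omega\ge\omega_1\}$ is compact. Indeed, it stays away from $\omega=\omega_0$ by part (i), from $\lambda=\omega$ by the previous step and continuity, and from $\lambda=\infty$ by \eqref{est:G}.

Near a point $(\omega_2,\lambda_2)$ of this set, $I+\cW R_0$ is a holomorphic Fredholm family in $(\omega,\lambda)$, by Proposition \ref{pr:branch}. A finite dimensional reduction shows that it fails to be invertible exactly on the zero set of a holomorphic function $d(\omega,\lambda)$. By the previous step, $d\neq0$ when $\omega$ is real and $\Im\lambda>0$. In particular $d(\omega_2,\cdot)\not\equiv0$. By the theorems of Weierstrass and Puiseux, the zero set is locally a finite union of branches
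$$\omega=\omega_2+s^p,\qquad\lambda=\lambda_2+\sum_{l\ge1}c_ls^l.$$
We claim that each branch is either a real analytic graph $\lambda=\lambda(\omega)$ over a two-sided neighborhood of $\omega_2$, or has no real point near $(\omega_2,\lambda_2)$ other than that point.

If the first case fails, let $c_ls^l$ be the first term that is not a real multiple of a power of $s^p$. The frequency $\omega$ is real on the rays $\arg s=\pi j/p$, $0\le j<2p$, and there
$$\Im\lambda=\Im(c_le^{i\pi jl/p})\,|s|^l+O(|s|^{l+1}).$$
If $p$ does not divide $l$, these $2p$ leading coefficients sum to zero and are not all zero. One of them is then positive, which is impossible. If $p$ divides $l$, then $c_l$ is not real and none of them is zero. This proves the claim.

Suppose that $\mathcal Z$ has a non-isolated point with $\omega\ge\omega_1$. By compactness there is one with the largest $\omega$. By the claim it lies on a real graph contained in $\mathcal Z$. This graph has points with larger $\omega$, and they are not isolated, a contradiction. So $\mathcal Z\cap\{\omega\ge\omega_1\}$ is finite. We take for $\mathcal N$ the projection of $\mathcal Z$ on the $\omega$ axis. $\Box$

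\section{Conclusions.}\label{se:concl}

We have shown that in 3-d the resolution into a ground state and radiation holds for all the powers left between the Strauss exponent and the long range exponent. The radiation decays at the free rate. At $\alpha=2/3$ its logarithmic phase is given by the same formula as in the absence of the potential and of the ground state.

Several cases are not covered. The size $\varepsilon_0$ of the neighborhood depends on the ground state, and we have not made it uniform as $\omega_*\to\omega_0$. We do not know whether the exceptional set $\mathcal N$ is empty, and the theorem says nothing at its points. For large focusing ground states, (H2) remains a hypothesis.

Internal modes would require a different argument. They decay slowly and would produce a localized source much larger than the $t^{-5/2}$ allowed by \eqref{est:Zloc}. For $\alpha<2/3$ the term $g(r)$ itself exceeds this size, and the factor $\|r\|_\infty^\alpha$ in Lemma \ref{le:comp} decays more slowly than $1/t$. We make no claim about the asymptotic profile in that range.

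\end{document}
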